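\documentclass{amsart}
\usepackage{amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Norm}{\mathcal{N}}
\newcommand{\ida}{{\mathfrak{a}}}
\newcommand{\idb}{{\mathfrak{b}}}
\newcommand{\idc}{{\mathfrak{c}}}
\newcommand{\idd}{{\mathfrak{d}}}
\newcommand{\idf}{{\mathfrak{f}}}
\newcommand{\idp}{{\mathfrak{p}}}
\newcommand{\eps}{\epsilon}
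\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Poles of discriminant series for wreath products]
{The Poles of the Discriminant Series for Wreath Products $C_2\wr H$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be a transitive group which occurs over a number field $k$, and suppose that there are $O(x^{\theta+\eps})$ extensions with group $H$ and discriminant of norm at most $x$, where $\theta<7/4$. We show that the Dirichlet series counting extensions with group $C_2\wr H$ continues to $\Re(s)>\max(1/2,\theta/2+1/8)$, with a single pole at $s=1$. For $\theta=1$ this replaces the abscissa $7/8$ of Kl\"uners by $5/8$. For $\theta<3/4$ the half-plane is best possible: we continue the series further and determine the exact order of its pole at $s=1/2$. The main step shows that the sum of the $L$--series of all quadratic class group characters of a number field satisfies the convexity bound for a single one of them.
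\end{abstract}

\maketitle

\section{Introduction}

We fix a number field $k$ and take all fields inside one algebraic closure $\bar\Q$. For an extension $L/k$ of degree $n$, the symbol $\Gal(L/k)$ stands for the Galois group of the normal closure, acting on the $n$ embeddings of $L$ over $k$. We write $\Norm$ for the absolute norm. To a transitive group $G\le S_n$ we attach
$$Z(k,G;x):=\#\{L/k:\Gal(L/k)=G,\ \Norm(d_{L/k})\le x\},\qquad
\Phi_{k,G}(s):=\sum_{\Gal(L/k)=G}\Norm(d_{L/k})^{-s},$$
where groups are compared up to permutation isomorphism. Malle \cite{Ma1,Ma2} has predicted the growth of $Z(k,G;x)$. We are concerned with the following case.

\begin{conjecture}[Malle]\label{con}
If $G$ contains a transposition, then $Z(k,G;x)\sim c(k,G)x$ for some $c(k,G)>0$.
\end{conjecture}

From now on let $G=C_2\wr H$, where $H\le S_d$ is transitive and $d\ge2$. We assume that $H$ occurs over $k$ and that, for some $\theta\ge0$,
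\begin{equation}\label{eq:hyp}
Z(k,H;x)=O_{k,H,\eps}(x^{\theta+\eps})\quad\text{for all }\eps>0.
\end{equation}
Building on the work of Cohen, Diaz y Diaz and Olivier \cite{CDO} on $D_4$, Kl\"uners \cite{Kl} proved Conjecture~\ref{con} for $G$ when $\theta=1$, and continued $\Phi_{k,G}$ to $\Re(s)>7/8$. Alberts, Lemke Oliver, Wang and Wood \cite{ALWW} obtained the asymptotic formula for $\theta<3/2$. The bounds for $2$--torsion in class groups of \cite{BSTTTZ,LS} extend this range by an amount which tends to $0$ as $d$ grows. Chakraborty \cite{Ch} gave power saving error terms for $\theta\le3/2$. The exponent in his general theorem is at least $3/4$, and it tends to $1$ with the degree. We refer to \cite{AB} for an approach to wreath products by multiple Dirichlet series, and to \cite{MT,BMPWW} for the groups $H=C_2$ and $H=S_4$.

Our main results are Theorems~\ref{main} and~\ref{second}. The first says that for $\theta<7/4$ the series $\Phi_{k,G}$ continues to
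$$\Re(s)>\max\Bigl(\frac12,\ \frac\theta2+\frac18\Bigr),$$
and that a simple pole at $1$ is its only singularity there. Under the hypothesis of Kl\"uners this is the half-plane $\Re(s)>5/8$. Conjecture~\ref{con} follows for $\theta<7/4$, with a power saving which does not depend on the degree (Corollary~\ref{sharp}).

The second says that for $\theta<3/4$ the series continues across the line $\Re(s)=1/2$ and has a pole at $s=1/2$. The order of this pole is the number $\nu$ of orbits of $H$ on two-element subsets of $\{1,\dots,d\}$. Thus the half-plane of the first theorem is optimal in this range, and smoothed counting functions have a negative secondary term of size $x^{1/2}(\log x)^{\nu-1}$ (Corollary~\ref{smooth}). Malle's conjecture allows $\theta=1/2$ for every $H$ without a transposition. This is known for such $H$ when they are nilpotent or regular (Corollary~\ref{examples}).

As in \cite{CDO,Kl}, we sum the series $\Phi_{K,C_2}$ over the fields $K$ with group $H$. Each of these series is built from about $|\Cl_K[2]|$ Hecke $L$--series. If $|\Cl_K[2]|\ll d_K^{\lambda+\eps}$ and the convexity bound is applied to each $L$--series, one arrives at the abscissa $(2\theta+2\lambda+1)/5$. For $\theta=1$ this is $4/5$ when $\lambda=1/2$ and $7/10$ when $\lambda=1/4$. To reach $5/8$ in this way one needs $\lambda=1/16$, which is available only for special $H$, such as $2$--groups \cite{KW}. We estimate the sum of the $L$--series as a whole instead, and show that on the critical line the number of summands costs nothing (Theorem~\ref{quadratic}). This comes from a bound for the number of ideals of small norm in the principal genus (Theorem~\ref{ideals}). To prove that bound we adapt the system of inequalities of Eskin, Margulis and Mozes \cite[\S5]{EMM} to a random walk on ideal lattices, whose steps are squares of small prime ideals. The use of small primes and of the Arakelov class group in questions on class group torsion goes back to Ellenberg and Venkatesh \cite{EV2}. For the pole at $1/2$ we use Poisson summation in Galois cohomology, in the manner of Alberts and O'Dorney \cite{AO}.

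We rely on one deep recent result, the zero-free half-plane for Dedekind zeta functions quoted as Theorem~\ref{zerofree}. For primitive $H$, Theorem~\ref{main} can be proved without it (Remark~\ref{primitive}).

One would like to have the abscissa $\max(1/2,\theta/2)$ for all $\theta<2$. We obtain this only for $\theta\le3/4$. For larger $\theta$ our method would need to break the convexity bound as well as the corresponding bound for $|\Cl_K[2]|$.

\section{Hecke $L$--series and primes of small norm}\label{sec:hecke}

We write $s=\sigma+it$. Let $K$ be a number field of degree $m$ with absolute discriminant $d_K$, class group $\Cl_K$ and regulator $\Reg_K$. The letter $\eps$ denotes an arbitrarily small positive number, and $A$ a positive constant depending only on $m$. Both may change from line to line. In Sections~\ref{sec:hecke}--\ref{sec:quad}, implied constants depend only on $m$ and on the small parameters $\eps$ and $\eta$. We use the classical estimates (see \cite{Nar})
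\begin{equation}\label{eq:class}
\res_{s=1}\zeta_K(s)\ll d_K^\eps,\qquad |\Cl_K|\ll|\Cl_K|\Reg_K\ll d_K^{1/2+\eps}.
\end{equation}

By a quadratic character of $K$ we mean an idele class character $\chi$ with $\chi^2=1$, the trivial one included. Let $L(s,\chi)$ be its primitive $L$--series, let $\idf$ be its finite conductor, and put $q:=d_K\Norm(\idf)$. Since $L(s,\chi)$ is a Dedekind zeta function or a quotient of two such functions, we have
\begin{equation}\label{eq:fe}
q^{s/2}\gamma(s)L(s,\chi)=q^{(1-s)/2}\gamma(1-s)L(1-s,\chi).
\end{equation}
Here $\gamma(s)$ is a product of $m$ factors $\pi^{-s/2}\Gamma(s/2)$ or $\pi^{-s/2}\Gamma((s+1)/2)$, determined by the infinite components of $\chi$. The convexity bound \cite[(5.20)]{IK} gives
\begin{equation}\label{eq:convex}
(s-1)L(s,\chi)\ll q^{\max(0,1-\sigma)/2+\eps}(1+|t|)^A\qquad(0\le\sigma\le4),
\end{equation}
and the factor $s-1$ may be omitted if $\chi\neq1$.

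The following theorem extends the quasi-Riemann hypothesis of \cite{OAI} to all number fields. It is due to Cureton and Thorner \cite[Theorem 1.1 and Corollary 1.2]{CT}. See also Liu \cite{Liu}, who records their statement and also proves a zero-free half-plane over every number field.

\begin{theorem}\label{zerofree}
Put $\beta:=31/32$. The Dedekind zeta function and the finite order Hecke $L$--series of any number field have no zeros with $\sigma>\beta$.
\end{theorem}

Any fixed $\beta<1$ would serve. Its value matters only in Corollary~\ref{sharp}. We need two standard consequences.

\begin{lemma}\label{littlewood}
Let $F(s):=L(s,\chi)$ for a quadratic character $\chi\ne1$, or $F(s):=\frac{s-1}{s+1}\zeta_K(s)$ for $\chi=1$. For $\sigma\ge\beta+\eps$ we have
$$F(s)^{\pm1}\ll\bigl(q(1+|t|)\bigr)^\eps\quad\text{and}\quad \frac{F'}{F}(s)\ll\log\bigl(3q(1+|t|)\bigr).$$
\end{lemma}
\begin{proof}
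We follow Littlewood. Put $\ell:=\log(3q(1+|t|))$. The function $\log F$ is analytic for $\sigma>\beta$ and is $O(1)$ for $\sigma\ge3/2$. By \eqref{eq:convex}, its real part is at most $O(\ell)$ on the disc of radius $2-\beta$ around $2+it$. The Borel--Carath\'eodory inequality shows that $\log F$ and $F'/F$ are $O(\ell)$ on the concentric disc of radius $2-\beta-\eps/2$. The three circles theorem, with inner radius $1/2$, then gives $\log F\ll\ell^{1-c}$ on the disc of radius $2-\beta-\eps$, for some $c=c(\eps)>0$.
\end{proof}

Let $\PP(Q)$ be the set of prime ideals $\idp$ of $K$ whose norm is a prime number $p\in[Q,2Q]$ with $p\nmid d_K$. For these we have $\OO_K/\idp^2\cong\Z/p^2\Z$.

\begin{lemma}\label{primes}
For $\eta>0$ there is a constant $C=C(m,\eta)$ such that $|\PP(Q)|\gg Q/\log Q$ for all $Q\ge Cd_K^\eta$.
\end{lemma}
\begin{proof}
Fix a nonzero smooth function $w\ge0$ supported in $[1,2]$. We express the following sum as a Mellin integral of $-\zeta_K'/\zeta_K$ and move the contour to $\sigma=(1+\beta)/2$. Lemma~\ref{littlewood} gives
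$$\sum_{\idp}\sum_{j\ge1}w\bigl(\Norm(\idp)^j/Q\bigr)\log\Norm(\idp)=Q\int_1^2 w(u)\,du+O\bigl(Q^{(1+\beta)/2}\log(3d_K)\bigr).$$
The terms for which $\Norm(\idp)^j$ is not a prime number, or is a prime dividing $d_K$, contribute $O((Q^{1/2}+\log(3d_K))\log Q)$.
\end{proof}

\begin{lemma}\label{selmer}
Let $S$ be a finite set of places of $K$ containing those above $2$ and $\infty$. At most $2^{|S|}|\Cl_K[2]|$ classes $\xi\in K^*/K^{*2}$ have $K(\sqrt\xi)/K$ unramified outside $S$.
\end{lemma}
\begin{proof}
These are the classes with even valuation outside $S$. They form an extension of the $2$--torsion of the $S$--class group by the group of $S$--units modulo squares, and the latter group has order $2^{|S|}$.
\end{proof}

\section{Ideal lattices and square classes}\label{sec:lattice}

In this section $B$ is a subgroup of $\Cl_K$ which contains all squares. We want to estimate
$$N_B(x):=\#\{0\ne\ida\subseteq\OO_K:[\ida]\in B,\ \Norm(\ida)\le x\}.$$

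\begin{definition}
Let $\Lambda$ be a lattice of determinant $1$ in a Euclidean space of dimension $m$. For $0\le i\le m$, let $\alpha_i(\Lambda)$ be the maximum of $1/\det\Delta$ over all subgroups $\Delta\le\Lambda$ of rank $i$. Here $\det\Delta$ is the covolume of $\Delta$ in its real span, so that $\alpha_0=\alpha_m=1$.
\end{definition}

We recall some facts from the geometry of numbers. By Minkowski's second theorem, $1/\alpha_i$ is comparable with the product of the first $i$ successive minima. Hence $\alpha_i\gg1$ and
\begin{equation}\label{eq:points}
\#\{v\in\Lambda:\|v\|\le r\}\ll r^m\sum_{i=0}^m\alpha_i(\Lambda)\qquad(r\ge1).
\end{equation}
The dual lattice satisfies $\alpha_i(\Lambda^*)=\alpha_{m-i}(\Lambda)$. For primitive subgroups $\Delta,\Delta'\le\Lambda$ we have (see \cite[Lemma 5.6]{EMM})
\begin{equation}\label{eq:submod}
\det(\Delta\cap\Delta')\det(\Delta+\Delta')\le\det\Delta\,\det\Delta'.
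\end{equation}

We give $K\otimes\R$ the norm $\|v\|^2=\sum|\omega(v)|^2$, the sum being over all embeddings $\omega:K\to\C$. Let $\HH$ be the group of those $u\in K\otimes\R$ which are real and positive at every infinite place and have $\Norm(u)=1$. For a fractional ideal $\ida$ and $u\in\HH$, the lattice
$$\Lambda(\ida,u):=\bigl(d_K^{1/2}\Norm(\ida)\bigr)^{-1/m}u\,\ida$$
has determinant $1$. If $v\in\Lambda(\ida,u)$ is the vector belonging to $0\ne\xi\in\ida$, then
\begin{equation}\label{eq:norm}
1\le\Norm(\xi\ida^{-1})=d_K^{1/2}|\Norm(v)|\le d_K^{1/2}\|v\|^m.
\end{equation}
All successive minima are therefore at least $d_K^{-1/(2m)}$, and so
\begin{equation}\label{eq:trivial}
\alpha_i(\Lambda(\ida,u))\ll d_K^{1/2}.
\end{equation}

The Arakelov class group is the group of pairs $(\ida,u)$ modulo the pairs $(\xi\OO_K,|\Norm(\xi)|^{1/m}|\xi|^{-1})$ with $\xi\in K^*$, where $|\xi|$ is taken place by place. Equivalent pairs give isometric lattices, so the $\alpha_i$ are continuous functions on this group. Let $U$ be the subgroup defined by $[\ida]\in B$. It is an extension of $B$ by the compact torus $\HH/|\OO_K^*|$. We integrate over $U$ with respect to its Haar probability measure.

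\begin{proposition}\label{mean}
For $0\le i\le m$ we have $\int_U\alpha_i\ll d_K^\eps$.
\end{proposition}
\begin{proof}
Let $0<\eta<1/2$, $\kappa:=1-\eta$ and $Q:=Cd_K^\eta$, with $C$ large in terms of $m$ and $\eta$. Put $I_i:=\int_U\alpha_i^\kappa$. Let $\idd$ be the different of $K$. The dual of $\Lambda(\ida,u)$ is isometric to $\Lambda(\idd^{-1}\ida^{-1},u^{-1})$. By a theorem of Hecke \cite[Ch.~XIII, Theorem 13]{We}, the class of $\idd$ is a square. Thus duality is a measure preserving map of $U$ to itself, and $I_i=I_{m-i}$.

Now let $1\le i\le m/2$ and $\Lambda=\Lambda(\ida,u)$. For $\idp\in\PP(Q)$ of norm $p$, put
$$\Lambda_\idp:=\Lambda(\idp^2\ida,u)=p^{-2/m}\,\idp^2\Lambda.$$
Since $\idp^2\Lambda\subseteq\Lambda$, we always have
\begin{equation}\label{eq:step}
\alpha_i(\Lambda_\idp)\le p^{2i/m}\alpha_i(\Lambda)\le 2Q\,\alpha_i(\Lambda).
\end{equation}
Choose $\Delta\le\Lambda$ of rank $i$ with $\det\Delta=1/\alpha_i(\Lambda)$. It is primitive. We distinguish two cases.

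Suppose first that there is a primitive subgroup $\Delta'\ne\Delta$ of rank $i$ with $\det\Delta'\le4Q^2\det\Delta$. Then $\Delta\cap\Delta'$ has rank $i-j$ for some $1\le j\le i$. From \eqref{eq:submod} we get $\alpha_i(\Lambda)^2\le4Q^2\alpha_{i-j}(\Lambda)\alpha_{i+j}(\Lambda)$. By \eqref{eq:step}, every $\idp\in\PP(Q)$ satisfies
$$\alpha_i(\Lambda_\idp)\le4Q^2\bigl(\alpha_{i-j}(\Lambda)\alpha_{i+j}(\Lambda)\bigr)^{1/2}.$$

Suppose next that there is no such $\Delta'$. As $\det\Delta\ll1$, the group $\Delta$ contains a nonzero vector of length $O(1)$. Let $\xi\in\ida$ be the corresponding element. By \eqref{eq:norm}, the ideal $\xi\ida^{-1}$ has $O(\log(3d_K))$ prime divisors. Let $\idp\in\PP(Q)$ be none of them. Then $\xi$ generates the group $\ida/\idp^2\ida\cong\Z/p^2\Z$, so $\Delta\cap\idp^2\Lambda$ has index $p^2$ in $\Delta$. A subgroup of $\idp^2\Lambda$ of rank $i$ lies either in $\Delta$ or in another primitive subgroup of $\Lambda$ of rank $i$. In both cases its determinant is at least $p^2\det\Delta$. Hence
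$$\alpha_i(\Lambda_\idp)\le p^{2i/m-2}\alpha_i(\Lambda)\le Q^{-1}\alpha_i(\Lambda).$$
For the excluded primes we use \eqref{eq:step}. By Lemma~\ref{primes}, the average of $\alpha_i(\Lambda_\idp)^\kappa/\alpha_i(\Lambda)^\kappa$ over $\PP(Q)$ is at most
$$Q^{-\kappa}+O\bigl(Q^{\kappa-1}\log(Q)\log(3d_K)\bigr),$$
and this is at most $1/2$ if $C$ is large enough.

In both cases we have shown that
$$\frac1{|\PP(Q)|}\sum_{\idp\in\PP(Q)}\alpha_i(\Lambda_\idp)^\kappa\le\frac12\alpha_i(\Lambda)^\kappa+4Q^2\sum_{j=1}^{i}\bigl(\alpha_{i-j}(\Lambda)\alpha_{i+j}(\Lambda)\bigr)^{\kappa/2}.$$
The map $\Lambda\mapsto\Lambda_\idp$ is translation by $(\idp^2,1)\in U$, so the left side has integral $I_i$. With $W:=8mQ^2$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:system}
I_i\le W\max_{1\le j\le\min(i,m-i)}(I_{i-j}I_{i+j})^{1/2}.
\end{equation}
By the symmetry $I_i=I_{m-i}$, this holds for all $0<i<m$.

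Let $\mu$ be the maximum of $I_iW^{-2i(m-i)}$ for $0\le i\le m$. For $0<i<m$ we have $(I_{i-j}I_{i+j})^{1/2}\le\mu W^{2i(m-i)-2j^2}$, so \eqref{eq:system} gives $I_iW^{-2i(m-i)}\le\mu/W<\mu$. The maximum is therefore attained at $i=0$ or $i=m$, and $\mu=1$. Hence $I_i\le W^{m^2/2}\ll d_K^{m^2\eta}$. Finally \eqref{eq:trivial} gives $\int_U\alpha_i\ll d_K^{\eta/2}I_i$, and we take $\eta$ small.
\end{proof}

\begin{theorem}\label{ideals}
For every subgroup $B\le\Cl_K$ containing all squares and all $x\ge1$,
$$[\Cl_K:B]\,N_B(x)\ll d_K^\eps\bigl(x+d_K^{1/4}x^{1/2}\bigr).$$
\end{theorem}
\begin{proof}
First let $x\ge d_K^{1/2}$. Put $r:=2\sqrt m\,(x/d_K^{1/2})^{1/m}$, and let $n_r(\Lambda)$ be the number of nonzero vectors in $\Lambda$ of length at most $r$. We give $\HH$ the Lebesgue measure in logarithmic coordinates (mass $1$ if $\HH$ is trivial). Then $\HH/|\OO_K^*|$ has volume comparable with $\Reg_K$. Unfolding the integral gives
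$$|B|\Reg_K\int_Un_r\gg\sum_{\idb}\sum_{\xi}\vol\bigl\{u\in\HH:\|u\xi\|\le2\sqrt m\,(x\Norm(\idb))^{1/m}\bigr\},$$
where $\idb$ runs over representatives of the classes in $B$, and $\xi$ over the nonzero elements of $\idb$ modulo units. The ideal $\xi\idb^{-1}$ runs once through the integral ideals with class in $B$. If its norm is at most $x$, then the set on the right contains a translate of $\{u\in\HH:\|u\|\le2\sqrt m\}$, which has volume $\gg1$. So the right side is $\gg N_B(x)$. By \eqref{eq:points} and Proposition~\ref{mean}, we have $\int_Un_r\ll xd_K^{-1/2+\eps}$. Together with \eqref{eq:class} this gives
\begin{equation}\label{eq:large}
[\Cl_K:B]\,N_B(x)\ll d_K^\eps x\qquad(x\ge d_K^{1/2}).
\end{equation}

Now let $x<d_K^{1/2}$ and put $Q:=Cd_K^{\eta+1/4}x^{-1/2}$, with $C$ as in Lemma~\ref{primes}. If $\ida$ is counted by $N_B(x)$ and $\idp\in\PP(Q)$, then $\ida\idp^2$ is counted by $N_B(4Q^2x)$. Each ideal arises in this way $O(\log(3d_K))$ times. Lemma~\ref{primes} and \eqref{eq:large} give
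$$[\Cl_K:B]\,N_B(x)\ll d_K^\eps Qx\ll d_K^{1/4+\eta+\eps}x^{1/2},$$
and we take $\eta=\eps$.
\end{proof}

For later use we record the case $x=1$, $B=\Cl_K^2$:
\begin{equation}\label{eq:h2}
|\Cl_K[2]|\ll d_K^{1/4+\eps}.
\end{equation}

\section{Quadratic extensions}\label{sec:quad}

Our starting point is the following formula from \cite{CDO}.

\begin{theorem}[Cohen, Diaz y Diaz, Olivier]\label{cdo}
Let $K$ have $r_2(K)$ complex places. For $\sigma>1$,
$$\Phi_{K,C_2}(s)=-1+\frac{2^{-r_2(K)}}{\zeta_K(2s)}\sum_{\idc\mid2\OO_K}\Norm(2\OO_K/\idc)^{1-2s}\sum_\chi L^{\idc}(s,\chi).$$
Here $\chi$ runs over the quadratic characters of the ray class group modulo $\idc^2$, and $L^\idc$ is the $L$--series without the Euler factors at the primes dividing $\idc$. The residue at $s=1$ is
$$R(K):=2^{-r_2(K)}\frac{\res_{s=1}\zeta_K(s)}{\zeta_K(2)}.$$
\end{theorem}

Let $\X$ be the group of quadratic characters of $K$ which are unramified outside $2$ and $\infty$. Let $\X_0$ be the subgroup of those whose local components above $2$ and $\infty$ are trivial. Then $[\X:\X_0]\ll1$. Moreover $\X_0$ is the character group of $\Cl_K/B$, where $B$ is generated by the squares and the primes above $2$.

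\begin{proposition}\label{coset}
Let $\chi_0\in\X$ and $F(s):=\sum_{\chi\in\chi_0\X_0}L(s,\chi)$. For $1/4\le\sigma\le2$ we have
$$(s-1)F(s)\ll d_K^{1/4+\max(0,1/2-\sigma)+\eps}(1+|t|)^A.$$
\end{proposition}
\begin{proof}
Write $F(s)=\sum_na_nn^{-s}$. Orthogonality of characters and Theorem~\ref{ideals} give
\begin{equation}\label{eq:coeff}
\sum_{n\le x}|a_n|\le[\Cl_K:B]\,N_B(x)\ll d_K^\eps\bigl(x+d_K^{1/4}x^{1/2}\bigr).
\end{equation}
This proves the claim for $\sigma=2$.

All characters in $\chi_0\X_0$ have the same gamma factor $\gamma$ and the same $q$, and $d_K\le q\ll d_K$. Hence $F$ satisfies \eqref{eq:fe}. Let $\sigma=1/2$. Summing the approximate functional equation \cite[Theorem 5.3]{IK} over the coset, we find
$$F(s)=\sum_n\frac{a_n}{n^s}V_s\Bigl(\frac n{\sqrt q}\Bigr)+q^{1/2-s}\frac{\gamma(1-s)}{\gamma(s)}\sum_n\frac{a_n}{n^{1-s}}V_{1-s}\Bigl(\frac n{\sqrt q}\Bigr)+\rho(s),$$
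where
$$V_s(y):=\frac1{2\pi i}\int_{\Re(z)=2}y^{-z}e^{z^2}\frac{\gamma(s+z)}{\gamma(s)}\frac{dz}z.$$
The factor in front of the second sum has absolute value $1$. The term $\rho(s)$ comes from the two poles of the completed zeta function and occurs only if $\chi_0\in\X_0$. By \eqref{eq:class} and Stirling's formula,
$$\rho(s)\ll d_K^{1/4+\eps}e^{-t^2}|\gamma(s)|^{-1}\ll d_K^{1/4+\eps}.$$
Integrating on $\Re(z)=2$ for $y\ge1$, and moving the contour to $\Re(z)=-1/4$ for $y<1$, we see that $V_s(y)\ll(1+|t|)^A(1+y)^{-2}$. We split the sums into dyadic ranges. By \eqref{eq:coeff} they are
$$\ll(1+|t|)^Ad_K^\eps\sum_{j\ge0}\bigl(2^{j/2}+d_K^{1/4}\bigr)\bigl(1+2^j/\sqrt q\bigr)^{-2}\ll(1+|t|)^Ad_K^{1/4+2\eps}.$$
This proves the claim for $\sigma=1/2$. The Phragm\'en--Lindel\"of principle gives it for $1/2\le\sigma\le2$, and the functional equation for $1/4\le\sigma\le1/2$.
\end{proof}

\begin{theorem}\label{quadratic}
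The function $(s-1)\Phi_{K,C_2}(s)$ is analytic for $\sigma>\beta/2$. For $(1+\beta)/4\le\sigma\le2$ we have
$$(s-1)\Phi_{K,C_2}(s)\ll d_K^{1/4+\max(0,1/2-\sigma)+\eps}(1+|t|)^A.$$
For $\beta+\eps\le\sigma\le2$ the exponent $A$ may be replaced by $1+\eps$.
\end{theorem}
\begin{proof}
There are $O(1)$ ideals $\idc$ in Theorem~\ref{cdo}. For each of them the characters $\chi$ form a union of $O(1)$ cosets of $\X_0$ in $\X$. The quotient $L^\idc(s,\chi)/L(s,\chi)$ depends only on the coset, is entire, and is $O(1)$ for $\sigma\ge0$. The factor $1/\zeta_K(2s)$ is analytic for $\sigma>\beta/2$ and is estimated by Lemma~\ref{littlewood}. So the first two assertions follow from Proposition~\ref{coset}. For the last one we apply Lemma~\ref{littlewood} to each $L$--series and bound their number by \eqref{eq:h2}.
\end{proof}

\section{Proper subgroups of wreath products}\label{sec:sub}

We return to the base field $k$ and the transitive group $H\le S_d$ with $d\ge2$. Implied constants may now depend on $k$ and $d$. Let $\K_H$ be the set of extensions $K/k$ with $\Gal(K/k)=H$, and fix $K\in\K_H$. If $L/K$ is quadratic, then $\Gal(L/k)$ is a subgroup of $C_2\wr H$.

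\begin{definition}
We put $Y_K(s):=\sum_L\Norm(d_{L/K})^{-s}$, where $L$ runs over the quadratic extensions of $K$ with $\Gal(L/k)\ne C_2\wr H$. We write $\nu\ge1$ for the number of orbits of $H$ on the two-element subsets of $\{1,\dots,d\}$.
\end{definition}

Let $\Gamma:=\Gal(\bar\Q/k)$, let $\tilde K$ be the normal closure of $K/k$, and let $\Omega$ be the set of embeddings of $K$ over $k$. Consider the permutation module $M:=\F_2^\Omega$. The weight $|e|$ of $e\in M$ is its number of nonzero coordinates. By transitivity, a proper submodule of $M$ contains no vector of weight $1$.

Shapiro's lemma and Kummer theory give $H^1(k,M)=K^*/K^{*2}$. If a cocycle $c$ represents a nontrivial class $\xi$, then $g\in\Gamma$ acts on the $2d$ embeddings of $K(\sqrt\xi)$ as $(c(g),g|_\Omega)\in M\rtimes H=C_2\wr H$. We thus get the full wreath product exactly when the submodule $c(\Gal(\bar\Q/\tilde K))$ equals $M$. For a submodule $T\le M$, let $E_T$ be the group of classes $\xi$ with $c(\Gal(\bar\Q/\tilde K))\subseteq T$, and put
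$$Y_{K,T}(s):=\sum_{\xi\in E_T}\Norm\bigl(d_{K(\sqrt\xi)/K}\bigr)^{-s}.$$
The series $1+Y_K$ is the corresponding sum over the union of the $E_T$ with $T\neq M$, and $E_T\cap E_{T'}=E_{T\cap T'}$. By inclusion and exclusion,
\begin{equation}\label{eq:incl}
1+Y_K(s)=\sum_{T\ne M}n_TY_{K,T}(s)\quad\text{with integers }n_T\ll1.
\end{equation}

Let $S$ be the set of places of $k$ which are infinite or divide $2d_K$. For fixed $C$ we have $C^{|S|}\ll d_K^\eps$. For $\idp\notin S$, let $\varphi_\idp$ be a Frobenius element. Evaluation at a generator of tame inertia gives, for every submodule $T$, a surjection
$$\partial_\idp:H^1(k_\idp,T)\to T^{\varphi_\idp}.$$
Its kernel is the group of unramified classes and has order $|T^{\varphi_\idp}|$. We have $\Norm(d_{K(\sqrt\xi)/K})=\prod_vD_v(\xi)$, where $v$ runs over the places of $k$ and the factor $D_v(\xi)\ge1$ is defined on $H^1(k_v,M)$. For $\idp\notin S$ this factor is $D_\idp(\xi)=\Norm(\idp)^{|\partial_\idp\xi|}$.

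\begin{lemma}\label{right}
Let $\delta>0$. For $\sigma\ge1/2+\delta$ the series $Y_K(s)$ converges absolutely and is $O_{\delta,\eps}(d_K^{1/4+\eps})$.
\end{lemma}
\begin{proof}
If $\xi\in E_T$ with $T\ne M$ and $\idp\notin S$, then $\partial_\idp\xi\in T$, so $|\partial_\idp\xi|\ne1$. By Lemma~\ref{selmer} and \eqref{eq:h2}, there are $O(d_K^{1/4+\eps})$ classes $\xi$ with prescribed values $\partial_\idp\xi$ for all $\idp\notin S$. Hence $Y_K(\sigma)\ll d_K^{1/4+\eps}\prod_\idp(1+2^d\Norm(\idp)^{-2\sigma})$.
\end{proof}

To pass the line $\sigma=1/2$ we use Poisson summation, as in \cite{AO}. Put $T^*:=\Hom(T,\F_2)$, and let $\langle\ ,\ \rangle_v$ be the local Tate pairing, with values in $\{\pm1\}$. For a function $f_v$ on $H^1(k_v,T)$ and $\lambda\in H^1(k_v,T^*)$, define
$$\hat f_v(\lambda):=|H^0(k_v,T)|^{-1}\sum_{\tau\in H^1(k_v,T)}f_v(\tau)\langle\tau,\lambda\rangle_v.$$
For a finite set of places $S'\supseteq S$, let $\Gamma_{S'}$ be the Galois group of the maximal extension of $k$ unramified outside $S'$.

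\begin{lemma}\label{poisson}
For all functions $f_v$, $v\in S'$, we have
$$\sum_{\tau\in H^1(\Gamma_{S'},T)}\ \prod_{v\in S'}f_v(\tau)=\frac{|H^0(k,T)|}{|H^0(k,T^*)|}\sum_{\lambda\in H^1(\Gamma_{S'},T^*)}\ \prod_{v\in S'}\hat f_v(\lambda).$$
\end{lemma}
\begin{proof}
All these cohomology groups are finite. By Poitou--Tate duality \cite[(8.6.10)]{NSW}, the images of the two global groups in the products of the local groups are exact annihilators of each other. Poisson summation for finite abelian groups gives the formula up to a constant independent of the $f_v$. For characteristic functions of subgroups the assertion is the Greenberg--Wiles formula \cite[(8.7.9)]{NSW}, and this determines the constant.
\end{proof}

\begin{proposition}\label{left}
The function $(2s-1)^\nu Y_K(s)$ continues analytically to $\sigma>1/3$. It is $O(d_K^A(1+|t|)^A)$ for $2/5\le\sigma\le2$, and its value $c_K$ at $s=1/2$ is positive.
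\end{proposition}
\begin{proof}
By \eqref{eq:incl}, it suffices to prove the continuation and the bound for $Y_{K,T}$ with $T\ne M$. Let $\iota:H^1(k,T)\to H^1(k,M)$ be the natural map. Its kernel is finite. By the inflation--restriction sequence, $E_T$ is the preimage of $H^1(\Gal(\tilde K/k),M/T)$ under the map $H^1(k,M)\to H^1(k,M/T)$. So $E_T$ is a union of $O(1)$ cosets $\xi_0+\iota H^1(k,T)$. The contribution of one coset, multiplied by $|\ker\iota|$, is
\begin{equation}\label{eq:cosetsum}
\sum_{\tau\in H^1(k,T)}\prod_vf_v(\tau),\qquad f_v(\tau):=D_v(\xi_0+\iota\tau)^{-s}.
\end{equation}

For $v\in S$ the transform $\hat f_v(\lambda)$ is entire in $s$ and is $O(1)$ for $\sigma\ge0$. Now let $\idp\notin S$. The function $f_\idp$ is invariant under unramified classes, so $\hat f_\idp(\lambda)=0$ unless $\lambda$ is unramified. For unramified $\lambda$ and $e=\partial_\idp\tau$ we have
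$$\langle\tau,\lambda\rangle_\idp=(-1)^{\lambda(\varphi_\idp)(e)}.$$
Indeed, functoriality for the map $\F_2\to T$, $1\mapsto e$, reduces this to the Hilbert symbol of a uniformizer and a unit. Since $\partial_\idp\xi_0\in T^{\varphi_\idp}$, a translation gives $\hat f_\idp(\lambda)=\pm P_{\idp,\lambda}(s)$, where
$$P_{\idp,\lambda}(s):=\sum_{e\in T^{\varphi_\idp}}(-1)^{\lambda(\varphi_\idp)(e)}\Norm(\idp)^{-|e|s}.$$
The sign is independent of $s$, and it is $+$ if $\partial_\idp\xi_0=0$. We apply Lemma~\ref{poisson} and let $S'$ increase. For $\sigma>1$ we find that \eqref{eq:cosetsum} equals
\begin{equation}\label{eq:dual}
\frac{|H^0(k,T)|}{|H^0(k,T^*)|}\sum_{\lambda\in H^1(\Gamma_S,T^*)}\pm\prod_{v\in S}\hat f_v(\lambda)\prod_{\idp\notin S}P_{\idp,\lambda}(s).
\end{equation}
Every extension of $k$ of degree at most $2\cdot d!$ which is unramified outside $S$ has absolute discriminant $O(d_K^A)$. Restricting cocycles to $\tilde K$ and using Lemma~\ref{selmer} and \eqref{eq:class} for $\tilde K$, we see that \eqref{eq:dual} has $O(d_K^A)$ terms.

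Fix a cocycle $\lambda$, and let $T_2$ be the set of vectors of weight $2$ in $T$. For $e\in T_2$, let $k_e\subseteq\tilde K$ be the fixed field of its stabilizer $\Gamma_e$. The cocycle relation shows that $\chi_e(g):=(-1)^{\lambda(g)(e)}$ is a character of $\Gamma_e$, and that $\chi_e(h^{-1}gh)=\chi_{he}(g)$ for $g\in\Gamma_{he}$. Therefore
$$\psi(g):=\sum_{e\in T_2,\ ge=e}\chi_e(g)$$
is the sum of the characters of $\Gamma$ induced by the $\chi_e$, where $e$ runs over representatives of $\Gamma\backslash T_2$. As $T$ has no vector of weight $1$,
$$P_{\idp,\lambda}(s)=1+\psi(\varphi_\idp)\Norm(\idp)^{-2s}+O(\Norm(\idp)^{-3\sigma}).$$
It follows that
\begin{equation}\label{eq:euler}
\prod_{\idp\notin S}P_{\idp,\lambda}(s)=J_\lambda(s)\prod_{e\in\Gamma\backslash T_2}L^S(2s,\chi_e).
\end{equation}
Here $L^S(s,\chi_e)$ is the $L$--series of a quadratic character of $k_e$, unramified outside $S$, with the Euler factors above $S$ removed. The Euler product $J_\lambda$ converges absolutely for $\sigma>1/3$ and is $O(1)$ for $\sigma\ge2/5$. There are at most $\nu$ of the $L$--series in \eqref{eq:euler}, and each has at most a simple pole at $s=1/2$. The continuation and the bound now follow from \eqref{eq:convex}.

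It remains to show that $c_K>0$. Let $T$ be the submodule of all vectors of even weight, so that $T_2$ has exactly $\nu$ orbits. Take $\xi_0=0$ and $s=\sigma>1/2$. For $v\in S$ we replace $f_v$ by the characteristic function of $0$. The resulting sum \eqref{eq:cosetsum} is at most $|\ker\iota|(1+Y_K(\sigma))$. It is still given by \eqref{eq:dual}, since both expressions converge absolutely. Now all signs are $+$, and $\hat f_v$ is a positive constant for $v\in S$.

For $0<z<1$ the function $e\mapsto z^{|e|}$ is positive definite on $M$, because its Fourier coefficients are products of factors $1\pm z$. The same is then true of its restriction to any subgroup. Hence $P_{\idp,\lambda}(\sigma)\ge0$, and we may discard all terms with $\lambda\ne0$. For $\lambda=0$ all the $\chi_e$ are trivial. Also $J_0(1/2)>0$, as this is an absolutely convergent product of positive numbers. So \eqref{eq:euler} gives $1+Y_K(\sigma)\gg_K(2\sigma-1)^{-\nu}$ as $\sigma\downarrow1/2$.
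\end{proof}

\begin{corollary}\label{strip}
For every $\eps>0$ there is a $\delta>0$, independent of $K$, such that
$$(2s-1)^\nu Y_K(s)\ll d_K^{1/4+\eps}(1+|t|)^A\qquad(1/2-\delta\le\sigma\le2).$$
\end{corollary}
\begin{proof}
Let $\delta<1/10$. For $\sigma\ge1/2+\delta$ we use Lemma~\ref{right}. We interpolate between this bound and the bound of Proposition~\ref{left} on $\sigma=2/5$. For $|\sigma-1/2|\le\delta$, the Phragm\'en--Lindel\"of principle gives the exponent $1/4+\eps/2+20A\delta$ of $d_K$. This is at most $1/4+\eps$ for small $\delta$.
\end{proof}

\section{Wreath products of the form $C_2\wr H$}\label{sec:main}

Let $G=C_2\wr H$. This group has only one system of blocks of size $2$. Indeed, each point $i$ is moved by a transposition $(i,i')\in G$. A block $\{i,j\}$ with $j\ne i'$ would meet its image $\{i',j\}$ without being equal to it. Thus an extension $L/k$ with group $G$ has exactly one intermediate field $K$ with $[L:K]=2$, and $K\in\K_H$. From $\Norm(d_{L/k})=\Norm(d_{K/k})^2\Norm(d_{L/K})$ we get the identity of Dirichlet series
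\begin{equation}\label{eq:tower}
\Phi_{k,G}(s)=\sum_{K\in\K_H}\frac{\Phi_{K,C_2}(s)-Y_K(s)}{\Norm(d_{K/k})^{2s}}.
\end{equation}

\begin{theorem}\label{main}
Assume that $\K_H\ne\emptyset$ and that \eqref{eq:hyp} holds with $\theta<7/4$. Put
$$\sigma_0:=\max\Bigl(\frac12,\ \frac\theta2+\frac18\Bigr).$$
Then $\Phi_{k,G}(s)$ converges for $\sigma>1$ and continues meromorphically to $\sigma>\sigma_0$, with polynomial growth in $t$ on closed vertical strips. Its only pole there is a simple pole at $s=1$, with residue
$$c(k,G)=\sum_{K\in\K_H}\frac{\res_{s=1}\zeta_K(s)}{2^{r_2(K)}\zeta_K(2)\Norm(d_{K/k})^2}>0.$$
\end{theorem}
\begin{proof}
Put $g_K(s):=(s-1)(2s-1)^\nu(\Phi_{K,C_2}(s)-Y_K(s))$, and recall that $d_K=d_k^d\Norm(d_{K/k})$. Let $\eps>0$. By Theorem~\ref{quadratic} and Corollary~\ref{strip}, there is a $\delta>0$ such that all $g_K$ are analytic for $\sigma\ge1/2-\delta$ and
$$g_K(s)\ll\Norm(d_{K/k})^{1/4+\eps}(1+|t|)^A\qquad(1/2-\delta\le\sigma\le2).$$
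By \eqref{eq:hyp}, the series $\sum_K\Norm(d_{K/k})^{-\theta-\eps}$ converges. Hence
$$g(s):=\sum_{K\in\K_H}g_K(s)\Norm(d_{K/k})^{-2s}$$
converges absolutely and locally uniformly, and is $O((1+|t|)^A)$, in the strip
\begin{equation}\label{eq:region}
\max\Bigl(\frac12-\delta,\ \frac\theta2+\frac18+\eps\Bigr)\le\sigma\le2.
\end{equation}
For small $\eps$ this strip contains $1$ in its interior. Each summand of \eqref{eq:tower} has nonnegative coefficients, so $\Phi_{k,G}$ converges for $\sigma>1$. The function $g(s)(s-1)^{-1}(2s-1)^{-\nu}$ continues it to the strip \eqref{eq:region}. Since the $Y_K$ are analytic at $1$, the residue there is $g(1)=\sum_KR(K)\Norm(d_{K/k})^{-2}$. Letting $\eps\to0$ finishes the proof.
\end{proof}

\begin{theorem}\label{second}
Assume that $\K_H\ne\emptyset$ and that \eqref{eq:hyp} holds with $\theta<3/4$. Then there is a $\delta>0$ such that $\Phi_{k,G}(s)$ continues meromorphically to $\sigma>1/2-\delta$, with polynomial growth in $t$ on closed vertical strips. Its only poles there are $s=1$ and $s=1/2$. The pole at $1/2$ has order exactly $\nu$, and with $c_K$ as in Proposition~\ref{left},
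$$\lim_{s\to1/2}(2s-1)^\nu\Phi_{k,G}(s)=-\sum_{K\in\K_H}\frac{c_K}{\Norm(d_{K/k})}<0.$$
\end{theorem}
\begin{proof}
For small $\eps$ the strip \eqref{eq:region} now contains the line $\sigma=1/2$ in its interior. Each $\Phi_{K,C_2}$ is analytic at $1/2$, and $\nu\ge1$. So $g_K(s)/(s-1)$ takes the value $-c_K$ at $s=1/2$, and we may sum these values over $K$.
\end{proof}

\begin{remark}\label{primitive}
For primitive $H$, Theorem~\ref{main} does not depend on Theorem~\ref{zerofree}. In the region $\sigma\ge1/2+\eps$ the factor $1/\zeta_K(2s)$ is trivially bounded, and Lemma~\ref{right} suffices for $Y_K$. So only the conclusion of Lemma~\ref{primes} is needed. By Lemke Oliver and Smith \cite[Theorem 1.9 and Proposition 1.12]{LS}, there is an exceptional subset of $\K_H$, with $O(x^{1/8})$ members of discriminant at most $x$, with the following property. Every other $K\in\K_H$ has $(1+o(1))y/\log y$ prime ideals of norm at most $y$, uniformly for $y$ larger than a fixed power of $\log(3d_K)$. These fields satisfy Lemma~\ref{primes}. For the exceptional fields, \eqref{eq:class} and \eqref{eq:convex} give $g_K(s)\ll d_K^{3/4+\eps}(1+|t|)^A$. This is enough because $3/4+1/8<1$.
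\end{remark}

We now translate the theorems into statements about counting functions. For a function $w$ on $[0,\infty)$ with compact support, put
$$Z_w(x):=\sum_{\Gal(L/k)=G}w\bigl(\Norm(d_{L/k})/x\bigr),\qquad\tilde w(s):=\int_0^\infty w(u)u^{s-1}\,du.$$
If $w$ is smooth, or continuous and piecewise linear, then Mellin inversion gives
\begin{equation}\label{eq:mellin}
Z_w(x)=\frac1{2\pi i}\int_{\sigma=2}\Phi_{k,G}(s)\tilde w(s)x^s\,ds.
\end{equation}

\begin{corollary}\label{sharp}
Under the assumptions of Theorem~\ref{main}, Conjecture~\ref{con} holds for $G=C_2\wr H$. More precisely,
$$Z(k,G;x)=c(k,G)x+O\bigl(x^{\max(31/32,\,\sigma_0)+\eps}\bigr).$$
\end{corollary}
\begin{proof}
Let $\sigma_1:=\max(\beta,\sigma_0)+\eps<1$. By \eqref{eq:tower}, Lemma~\ref{right} and the last assertion of Theorem~\ref{quadratic}, we have $(s-1)\Phi_{k,G}(s)\ll(1+|t|)^{1+\eps}$ for $\sigma_1\le\sigma\le2$. We bound the characteristic function of $[0,1]$ from above and below by functions $w$ which fall linearly from $1$ to $0$ on an interval of length $1/x$ next to $1$. They satisfy $\tilde w(1)=1+O(1/x)$ and $\tilde w(s)\ll\min(|s|^{-1},x|s|^{-2})$. Moving the contour in \eqref{eq:mellin} to $\sigma=\sigma_1$ gives $Z_w(x)=c(k,G)x+O(x^{\sigma_1+2\eps})$.
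\end{proof}

\begin{corollary}\label{smooth}
Let $w\ge0$ be a nonzero smooth function on $[0,\infty)$ with compact support. Under the assumptions of Theorem~\ref{main},
$$Z_w(x)=c(k,G)\tilde w(1)x+O_w(x^{\sigma_0+\eps}).$$
Under the assumptions of Theorem~\ref{second}, there are a $\delta>0$ and a polynomial $P_w$ of degree $\nu-1$ with negative leading coefficient such that
$$Z_w(x)=c(k,G)\tilde w(1)x+x^{1/2}P_w(\log x)+O_w(x^{1/2-\delta}).$$
In that case we also have
$$\liminf_{x\to\infty}\frac{Z(k,G;x)-c(k,G)x}{x^{1/2}(\log x)^{\nu-1}}<0.$$
\end{corollary}
\begin{proof}
The function $\tilde w$ is analytic for $\sigma>0$, decays rapidly in vertical strips, and has $\tilde w(1/2)>0$. The first two formulas follow by moving the contour in \eqref{eq:mellin}. For the last assertion we take $w$ nonincreasing and constant near $0$, and use
\[Z_w(x)-c(k,G)\tilde w(1)x=\int_0^\infty\bigl(Z(k,G;xu)-c(k,G)xu\bigr)\,|w'(u)|\,du.\qedhere\]
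\end{proof}

\begin{corollary}\label{examples}
The conclusions of Theorems~\ref{main} and~\ref{second} hold, with $\sigma_0=1/2$, over every number field $k$ in the following cases:
\begin{enumerate}
\item $H$ is nilpotent and contains no transposition.
\item $H$ is regular of order at least $3$ and occurs over $k$.
\end{enumerate}
\end{corollary}
\begin{proof}
Nilpotent groups occur over $k$ by the theorem of Shafarevich \cite[(9.6.1)]{NSW}. They satisfy Malle's predicted upper bound up to a factor $x^\eps$ in every transitive representation \cite{Al}. In the absence of a transposition this gives $\theta=1/2$. Regular groups of order $3$ and $4$ belong to the first case. For regular groups of larger order we may take $\theta=3/8$ by \cite[Proposition 1.3]{EV1}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} B.~Alberts, The weak form of Malle's conjecture and solvable groups, \emph{Res. Number Theory} 6 (2020), Paper No.~10.

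\bibitem{AB} B.~Alberts and A.~Bucur, Counting number fields using multiple Dirichlet series, arXiv:2602.23619.

\bibitem{ALWW} B.~Alberts, R.~J. Lemke Oliver, J.~Wang, and M.~M. Wood, Inductive methods for counting number fields, arXiv:2501.18574.

\bibitem{AO} B.~Alberts and E.~O'Dorney, Harmonic analysis and statistics of the first Galois cohomology group, \emph{Res. Math. Sci.} 8 (2021), Paper No.~50.

\bibitem{BSTTTZ} M.~Bhargava, A.~Shankar, T.~Taniguchi, F.~Thorne, J.~Tsimerman, and Y.~Zhao, Bounds on 2-torsion in class groups of number fields and integral points on elliptic curves, \emph{J. Amer. Math. Soc.} 33 (2020), 1087--1099.

\bibitem{BMPWW} S.~Bose, K.~J. McGown, I.~Panpaliya, N.~Welling, and L.~Williams, Counting $C_2\wr S_4$ fields with a power saving error term, arXiv:2512.21427.

\bibitem{Ch} A.~Chakraborty, A power-saving error term in counting $C_2\wr H$ extensions of an arbitrary base field parametrized by discriminants, arXiv:2511.19921.

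\bibitem{CDO} H.~Cohen, F.~Diaz y Diaz, and M.~Olivier, Enumerating quartic dihedral extensions of $\Q$, \emph{Compositio Math.} 133 (2002), 65--93.

\bibitem{CT} Cureton and Thorner, preprint, 2026; quoted from the introduction of \cite{Liu}, where it is reference [CT26].

\bibitem{EV1} J.~S. Ellenberg and A.~Venkatesh, The number of extensions of a number field with fixed degree and bounded discriminant, \emph{Ann. of Math.} 163 (2006), 723--741.

\bibitem{EV2} J.~S. Ellenberg and A.~Venkatesh, Reflection principles and bounds for class group torsion, \emph{Int. Math. Res. Not.} (2007), Art.~ID rnm002.

\bibitem{EMM} A.~Eskin, G.~Margulis, and S.~Mozes, Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture, \emph{Ann. of Math.} 147 (1998), 93--141.

\bibitem{IK} H.~Iwaniec and E.~Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., 2004.

\bibitem{Kl} J.~Kl\"uners, The distribution of number fields with wreath products as Galois groups, arXiv:1108.5597 (August 2011); \emph{Int. J. Number Theory} 8 (2012), 845--858.

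\bibitem{KW} J.~Kl\"uners and J.~Wang, $\ell$-torsion bounds for the class group of number fields with an $\ell$-group as Galois group, arXiv:2003.12161.

\bibitem{LS} R.~J. Lemke Oliver and A.~Smith, Faithful Artin induction and the Chebotarev density theorem, arXiv:2405.08383.

\bibitem{Liu} B.~Liu, Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis, arXiv:2610.26835.

\bibitem{Ma1} G.~Malle, On the distribution of Galois groups, \emph{J. Number Theory} 92 (2002), 315--329.

\bibitem{Ma2} G.~Malle, On the distribution of Galois groups, II, \emph{Experiment. Math.} 13 (2004), 129--135.

\bibitem{MT} K.~J. McGown and A.~Tucker, An improved error term for counting $D_4$-quartic fields, arXiv:2307.14564.

\bibitem{Nar} W.~Narkiewicz, \emph{Elementary and Analytic Theory of Algebraic Numbers}, 3rd ed., Springer, 2004.

\bibitem{NSW} J.~Neukirch, A.~Schmidt, and K.~Wingberg, \emph{Cohomology of Number Fields}, 2nd ed., Springer, 2008.

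\bibitem{OAI} OpenAI, The Quasi-Riemann Hypothesis: a zero-free half-plane $\Re s>7/8$, preprint, 2026, \url{https://github.com/openai/math}.

\bibitem{We} A.~Weil, \emph{Basic Number Theory}, 3rd ed., Springer, 1974.

\end{thebibliography}
\end{document}
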